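\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
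\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lra}{\longrightarrow}

\title[Homeomorphism groups are never homotopy discrete]{Homeomorphism groups of high-dimensional closed manifolds are never homotopy discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homeomorphism group of a closed hyperbolic manifold of dimension two or three has no higher homotopy groups. We show that no closed smooth manifold of dimension at least $118$ has this property, whatever its fundamental group. If for each $n$ the $n$th powers in the fundamental group fall into infinitely many conjugacy classes, we find a homotopy group which is not even finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $d$. Write $\Homeo_\partial(M)$ for the group of homeomorphisms fixing the boundary and, if $M$ is smooth, $\Diff_\partial(M)$ for the corresponding group of diffeomorphisms; we omit the subscript if $M$ is closed. Call such a group \emph{homotopy discrete} if its homotopy groups vanish in positive degrees, so that bundles with fibre $M$ are classified by their monodromy. In low dimensions this is the typical behaviour: it holds for closed hyperbolic surfaces \cite{Hamstrom, EE} and for closed hyperbolic $3$-manifolds \cite{Gabai}.

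In high dimensions one compares $\Homeo_\partial(M)$ with the monoid $G_\partial(M)$ of homotopy automorphisms, by means of the \emph{structure space} $\cS^{\Top}(M) := G_\partial(M)/\Homeo_\partial(M)$ and the exact sequence
\begin{equation}\label{eq:les}
\pi_{k+1} G_\partial(M) \lra \pi_{k+1}\cS^{\Top}(M) \lra \pi_k \Homeo_\partial(M).
\end{equation}
Surgery and pseudoisotopy theory provide many elements of the middle term. The difficulty is to show that they do not come from the left-hand term. This has been done for manifolds whose homotopy automorphisms are under control, such as tori \cite{Hatcher, HS} and hyperbolic manifolds \cite{FJ}. For a general manifold one can calculate neither $G_\partial(M)$ nor the algebraic $K$-theory of the fundamental group, and as far as we know it has been open whether there are closed manifolds of arbitrarily large dimension whose homeomorphism group is homotopy discrete. We show that there are no smooth ones.

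\begin{MainThm}\label{thm:A}
Let $M$ be a closed connected smooth manifold of dimension $d \geq 118$, orientable or not. Then
\begin{enumerate}[(i)]
\item $\pi_k \Homeo(M) \neq 0$ for some $k \in \{3, 16, 24, 26, 38\}$,
\item $\pi_k \Diff(M) \neq 0$ for some $k \in \{16, 26\}$.
\end{enumerate}
If $\pi_1(M)$ has more than two elements, then (i) holds for $\Homeo_\partial(M)$ and every compact connected topological manifold $M$ of such a dimension.
\end{MainThm}

Some hypothesis is needed in the presence of boundary, as $\Homeo_\partial(D^d)$ is contractible by the Alexander trick.

Our second theorem concerns finite generation. Extending work of Kupers \cite{Kupers}, Bustamante, Krannich and Kupers \cite{BKK} proved that the homotopy groups of $\Diff(M)$ are finitely generated if $M$ is closed, of even dimension at least $6$, and has finite fundamental group. Infinite generation is known for the aspherical manifolds mentioned above, for solid tori \cite{BG, BRW, FM}, and for many products $S^1 \times N$ with $N$ simply-connected \cite{FM}. We show that it is forced by a mild condition on the fundamental group alone.

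\begin{MainThm}\label{thm:B}
Let $M$ be a compact connected topological manifold of dimension $d \geq 82$. Suppose that for each $n \geq 1$ the $n$th powers in $\pi_1(M)$ fall into infinitely many conjugacy classes. Then for some $k \in \{16, 26\}$ the group $\pi_k \Homeo_\partial(M)$ is not finitely generated. If $M$ is smooth then neither is $\pi_k\Diff_\partial(M)$.
\end{MainThm}

The condition holds if $\pi_1(M)$ contains an undistorted infinite cyclic subgroup, since stable word length is a conjugacy invariant. This covers, for example, all infinite hyperbolic groups. It also holds if $\pi_1(M)$ has elements of arbitrarily large finite order, and it is inherited from quotients. We do not know whether it may be replaced by the assumption that $\pi_1(M)$ is infinite.

Both theorems come from a single family of diffeomorphisms of a solid torus, which stays non-trivial when implanted in other manifolds.

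\begin{MainThm}\label{thm:C}
Let $p \geq 5$ be a prime and $d \geq 18p-8$. There is a $k \in \{4p-4, 6p-4\}$ and a class
$$\omega \in \pi_k \Diff_\partial(S^1 \times D^{d-1})$$
such that the following hold for every locally flat embedding $e$ of $S^1 \times D^{d-1}$ in the interior of a compact connected $d$-manifold $M$.
\begin{enumerate}[(i)]
\item If the class $g \in \pi_1(M)$ of the core satisfies $g^{p^a} \neq 1$ for all $a \geq 0$, then $e_*\omega \neq 0 \in \pi_k \Homeo_\partial(M)$.
\item If $M$ and $e$ are smooth, then $e_*\omega \neq 0 \in \pi_k \Diff_\partial(M)$.
\end{enumerate}
\end{MainThm}

The first $p$-torsion classes of the solid torus \cite{GKM, Hesselholt, BRW} do not behave like this. Bustamante and Randal-Williams construct them from self-embeddings of $(S^1 \times D^{2n-1}) \# (S^n \times S^n)$, so they die in that manifold. We use instead a lift to the circle of torsion classes found by Rognes \cite{Rognes} in the smooth Whitehead spectrum of a point. We detect it with the cyclotomic trace of B\"okstedt, Hsiang and Madsen \cite{BHM}, which gives one invariant in $\bF_p$ for each conjugacy class of the fundamental group. The main point is Proposition \ref{prop:vanishing}: in the degrees we use, these invariants vanish on all homotopy automorphisms of all manifolds. They are therefore invariants of the topological bundle itself, and not only of a bundle with a fibre homotopy trivialisation. The dimension bounds come from Igusa's stability theorem, and we have nothing to say below them.

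\section{Parametrised torsion}\label{sec:torsion}

We begin by recalling what we need from the algebraic $K$-theory of spaces; see \cite{WW} for a survey. We write $A(X)$ for Waldhausen's spectrum, so $A(B\Gamma) = K(\bS[\Gamma])$ for a discrete group $\Gamma$. The Whitehead spectra $\Wh^{\Top}(X)$ and $\Wh^{\Diff}(X)$ are the cofibres of the assembly map $X_+ \wedge A(*) \to A(X)$ and of the unit $\Sigma^\infty_+ X \to A(X)$ respectively. Throughout, $\Cat$ denotes $\Top$ or $\Diff$, and $\cS^{\Diff}(M) := G_\partial(M)/\Diff_\partial(M)$.

Let $E \to B$ be a bundle of compact $\Cat$ manifolds and $f : E \to X$ be a map. The fibres, considered as spaces over $X$, define a map $\chi(E,f) : B \to \Omega^\infty A(X)$. Dwyer, Weiss and Williams \cite{DWW} construct a natural nullhomotopy of its composition to $\Omega^\infty\Wh^{\Cat}(X)$. A fibre homotopy equivalence $\varphi : E' \to E$ of such bundles gives a homotopy from $\chi(E', f\varphi)$ to $\chi(E,f)$, and together with the two nullhomotopies this defines the \emph{torsion}
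$$\tau(\varphi) : B \lra \Omega^{\infty+1}\Wh^{\Cat}(X).$$
In particular, each map $f : M \to X$ gives homomorphisms
$$\tau : \pi_s \cS^{\Cat}(M) \lra \pi_{s+1}\Wh^{\Cat}(X).$$

\begin{lemma}\label{lem:haut}
Let $s \geq 2$, let $f : M \to B\Gamma$ classify a covering $\widehat{M} \to M$, and let $P$ be the perfect $\bS[\Gamma]$-module $\Sigma^\infty_+\widehat{M}$. The restriction of $\tau$ to $\pi_s G_\partial(M)$ factors through the canonical map $\pi_s \Aut(P) \to \pi_{s+1}A(B\Gamma)$.
\end{lemma}

\begin{proof}
Let $\varphi_b$, for $b \in S^s$, be a based family of homotopy automorphisms. The components of the space of maps $M \to B\Gamma$ are aspherical, so the family $f\varphi_b$ can be deformed to the constant family $f$. This makes the $\varphi_b$ into automorphisms of $M$ over $B\Gamma$, and so gives an element of $\pi_s\Aut(P)$. After the deformation the two nullhomotopies in the definition of $\tau$ are equal and independent of $b$. What remains is the family of loops in $\Omega^\infty A(B\Gamma)$ defined by these automorphisms of $P$.
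\end{proof}

To construct bundles we use the space $\cH^{\Cat}(M)$ of $h$-cobordisms, in its model as the space of partitions $M \times [0,1] = W \cup_F W'$ which are standard near $\partial M \times [0,1]$ and in which $W$ is an $h$-cobordism on $M \times \{0\}$. Reflecting the interval gives an involution $I$ of this space. On the other hand, $A(X)$ has a canonical involution $x \mapsto \bar{x}$. For $X = B\Gamma$ it is induced by $P \mapsto \operatorname{Hom}_{\bS[\Gamma]}(P, \bS[\Gamma])$ and the inversion of $\Gamma$, cf.\ \cite[\S 5]{BM11}. We quote the following results.

\begin{theorem}\label{thm:quoted}
Let $s \geq 4$, and consider based families over $S^s$.
\begin{enumerate}[(i)]
\item The torsion satisfies $\tau(\psi\varphi) = \tau(\psi) + \tau(\varphi)$. For a family of partitions it satisfies $\tau(F \subset W') = \tau(W \subset W \cup_F W')$.
\item The map $\pi_s\cH^{\Cat}(M) \to \pi_{s+1}\Wh^{\Cat}(M)$ given by $\tau(M \times \{0\} \subset W)$ commutes with codimension zero embeddings and with forgetting smooth structures. For $\Cat = \Diff$ it is surjective if $d \geq 3s+1$.
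\item If $M$ is smooth and parallelised then, after inverting $2$, this map takes $I$ to $x \mapsto \epsilon_d \cdot \bar{x}$, for a sign $\epsilon_d$ which depends only on $d$.
\end{enumerate}
\end{theorem}

Part (i) consists of the composition rule and additivity; see \cite{Steimle}, and \cite{BDKW} for additivity in the smooth case. Part (ii) combines the stable parametrised $h$-cobordism theorem \cite{WJR}, its description by the torsion \cite{DWW}, and Igusa's stability theorem \cite{Igusa}. Part (iii) is due to Vogell \cite{Vogell}; see also \cite[\S 5.3]{ME}.

\begin{proposition}\label{prop:realise}
Let $N = S^1 \times D^{d-1}$, with $d \geq 3s+1$ and $s \geq 4$. For each $x \in \pi_{s+1}A(S^1)$ there is a $y \in \pi_s\cS^{\Diff}(N)$ such that for every codimension zero $\Cat$ embedding $e : N \to M$ we have
$$\tau(e_*y) = e_*(x + \epsilon_d \cdot \bar{x}) \in \pi_{s+1}\Wh^{\Cat}(M)[\tfrac{1}{2}].$$
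\end{proposition}

\begin{proof}
By (ii) there is a family of smooth partitions of $N \times [0,1]$ whose torsion is the image of $x$. Let $-y$ be the family of projections $F \to N$. Extend the partitions trivially to $M \times [0,1] = W \cup_F W'$. The projections $W \to M$ and $W' \to M$ are left inverse to the inclusions of the two ends, so they have torsions $-e_*x$ and $-\epsilon_d \cdot e_*\bar{x}$. By (i) we have
$$\tau(F \subset W') = \tau(W \subset M \times [0,1]) = \tau(W \to M) = -e_*x.$$
Hence the composition $F \subset W' \to M$ has torsion $-e_*(x + \epsilon_d \cdot\bar{x})$.
\end{proof}

\section{The trace}\label{sec:trace}

From now on we fix a prime $p \geq 5$ and an integer
$$s = 2i-1 \quad\text{with}\quad i \in \{2p-1, 3p-1\}.$$
The two values of $i$ have opposite parities, and neither is divisible by $p$ or by $p-1$. Recall that for $0 < m < 2p^2-2p-2$ the stable stem $(\pi^S_m)_{(p)}$ is $\bZ/p$ if $2p-2$ divides $m+1$, and is zero otherwise. This range includes $s$ and $s+1$, and in both of these degrees the group is zero. We write $\bT$ for the circle group and $C_n \subset \bT$ for its subgroup of order $n$.

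The following calculation is well known, cf.\ \cite{Rognes}.

\begin{lemma}\label{lem:CP}
The group $\pi_s^S(B\bT_+)_{(p)}$ has order $p$, and the inversion of $\bT$ acts on it by $(-1)^i$.
\end{lemma}

\begin{proof}
Write $i = mp-1$ with $m \in \{2,3\}$, and consider the $p$-local Atiyah--Hirzebruch spectral sequence. In total degree $s$ it has $m$ copies of $\bZ/p$, lying over $H_{2(i-l(p-1))}(B\bT)$ for $1 \leq l \leq m$. Inversion acts on each by $(-1)^i$. In total degrees $s \pm 1$ only the bottom row is non-zero, so the only relevant differentials are those leaving $H_{2i}(B\bT)$. The stable Hurewicz image in this group has index $i!$ by \cite{Mosher}, and the $p$-part of $i!$ is $p^{m-1}$. So a group of order $p$ remains.
\end{proof}

We identify this group with $\bF_p$ once and for all.

Recall from \cite[\S 5]{BHM} that there are compatible trace maps $A(X) \to (\Sigma^\infty_+ LX)^{C_n}$, where $LX$ is the free loop space and $n$ runs through the powers of $p$. For a pointed $\bT$-space $Z$ the tom Dieck splitting gives a projection $(\Sigma^\infty Z)^{C_n} \to \Sigma^\infty Z_{hC_n}$, natural in $Z$. After $p$-completion, the transfer maps identify the homotopy limit of the $\Sigma^\infty Z_{hC_n}$ with $\Sigma\Sigma^\infty Z_{h\bT}$. This produces natural maps
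\begin{equation}\label{eq:BHM}
A(X) \lra \TC(\bS[\Omega X]) \lra (\Sigma\Sigma^\infty_+ LX_{h\bT})^\wedge_p
\end{equation}
for connected $X$, where $\TC$ always denotes $p$-complete topological cyclic homology.

\begin{definition}
Composing \eqref{eq:BHM} with the map induced by $LX_{h\bT} \to B\bT \times \pi_0(LX)$, and using Lemma \ref{lem:CP}, we obtain a natural homomorphism
$$\lambda : \pi_{s+1}A(X) \lra \bF_p[\pi_0(LX)]$$
to the vector space with basis the conjugacy classes of $\pi_1(X)$. We use the same symbol for the homomorphism defined on $\pi_{s+1}\TC(\bS[\Omega X])$.
\end{definition}

The target really is a direct sum. Completion at $p$ does not change an $\bF_p$-vector space, and there is no contribution from the next degree down because a direct sum of finitely generated groups has no divisible subgroup.

The coefficient $\lambda_h$ of a conjugacy class $h$ can be found at a finite stage of the limit. Let $f_h : LX_+ \to S^0$ be the $\bT$-map which sends the component $h$ to the non-basepoint and everything else to the basepoint. The groups $\pi_*^S(BC_{n+})$ are finite in positive degrees, so the transfer $\bF_p \to \pi_{s+1}^S(BC_{n+})_{(p)}$ is injective when $n$ is a large power of $p$. The image of $\lambda_h$ under it is the composition
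\begin{equation}\label{eq:finite}
\pi_{s+1}A(X) \lra \pi_{s+1}^{C_n}(\Sigma^\infty_+LX) \overset{f_h}\lra \pi_{s+1}^{C_n}(\bS)_{(p)} \lra \pi_{s+1}^S(BC_{n+})_{(p)}.
\end{equation}

\begin{lemma}\label{lem:descend}
For connected $X$ the trace induces homomorphisms
$$\pi_{s+1}\Wh^{\Top}(X) \lra \bF_p[\pi_0(LX)]/\bF_p\cdot[1] \quad\text{and}\quad \pi_{s+1}\Wh^{\Diff}(*) \lra \bF_p.$$
\end{lemma}

\begin{proof}
The homomorphism $\lambda$ is induced by a natural map of spectra from $A(X)$ to $Q(X) := (\Sigma\Sigma^\infty_+(B\bT \times \pi_0(LX)))^\wedge_p$. This functor depends only on the set $\pi_0(LX)$, so its assembly map $X_+ \wedge Q(*) \to Q(X)$ factors through the summand $Q(*)$ of the trivial class. We get a map $\Wh^{\Top}(X) \to Q(X)/Q(*)$, which gives the first homomorphism. For the second, $\pi_{s+1}A(*) \to \pi_{s+1}\Wh^{\Diff}(*)$ is a $p$-local isomorphism, since $\pi_s^S$ and $\pi_{s+1}^S$ vanish at $p$.
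\end{proof}

Let $t$ be a generator of $\pi_1(S^1)$.

\begin{lemma}\label{lem:duality}
For $x \in \pi_{s+1}A(S^1)$ we have $\lambda_{t^m}(\bar{x}) = (-1)^{i+1}\lambda_{t^{-m}}(x)$.
\end{lemma}

\begin{proof}
For a small stable $\infty$-category $\cC$, reversing the cyclic bar construction gives a natural equivalence $\THH(\cC) \simeq \THH(\cC^{op})$. It is equivariant along the inversion of $\bT$, so it induces an equivalence on $C_n$-fixed points. We claim that the trace intertwines this with $K(\cC) \simeq K(\cC^{op})$. Indeed $\THH(-)^{C_n}$ is an additive invariant \cite{BM12}, so by \cite{BGT} a natural transformation $K(-) \to \THH(-)^{C_n}$ is determined up to homotopy by the image of $1 \in K_0(\bS)$. Both of the transformations being compared send it to the unit.

The duality functor of $\bS[\bZ]$-modules preserves the free module of rank one, and acts on its endomorphisms by $t \mapsto t^{-1}$. Under the trace the canonical involution therefore corresponds to the self-map of the space $N^{cy}(\bZ) \simeq LS^1$ which reverses and inverts the entries. This map exchanges the components $t^m$ and $t^{-m}$, and is equivariant along the inversion of $\bT$. In \eqref{eq:finite} it thus induces the inversion of $BC_n$. The transfer $\Sigma B\bT_+ \to BC_{n+}$ changes sign with the orientation of $\bT$, so on $\pi_s^S(B\bT_+)_{(p)}$ the induced map is minus the inversion. Now apply Lemma \ref{lem:CP}.
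\end{proof}

\section{Automorphisms of modules have no trace}\label{sec:vanishing}

\begin{proposition}\label{prop:vanishing}
For every group $\Gamma$ and every perfect $\bS[\Gamma]$-module $P$, the composition
$$\pi_s\Aut(P) \lra \pi_{s+1}A(B\Gamma) \overset{\lambda}\lra \bF_p[\pi_0(LB\Gamma)]$$
is zero.
\end{proposition}

We will deduce this from the following statement in equivariant stable homotopy theory, by passing to a universal example.

\begin{lemma}\label{lem:euler}
Let $n$ be a power of $p$ and $\rho$ be the real regular representation of $C = C_n$. The restriction of any stable $C$-map $f : S^{s\rho} \to \bS$ to the fixed sphere $S^s \subset S^{s\rho}$ is $p$-locally equivariantly nullhomotopic.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
As $s > 0$, each element of $\pi_s\Aut(P)$ has the form $1+a$ with $a \in \pi_s\End(P)$. Let $R = \Sigma^\infty \bigvee_{m \geq 0}(S^s)^{\wedge m}$ be the free associative ring spectrum on a class $u$ of degree $s$. Letting $u$ act by $a$ makes $P$ into an $R$-$\bS[\Gamma]$-bimodule, and so gives an exact functor $- \otimes_R P$ between perfect modules. The class of $1+a$ in $K_{s+1}(\bS[\Gamma])$ is the image of the class $\xi \in K_{s+1}(R)$ of $1+u$.

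The functor also induces a map of cyclotomic spectra $\THH(R) \to \THH(\bS[\Gamma])$, compatible with the trace \cite{BM12}. Fix a conjugacy class $h$ and compose with $f_h$, to get an equivariant map $\phi : \THH(R) \to \bS$. By \eqref{eq:finite} it is enough to show that, for each finite $p$-group $C \subset \bT$, the map $\phi$ annihilates the trace of $\xi$ in $\pi_{s+1}^C(\THH(R))_{(p)}$.

The equivariant spectrum $\THH(R)$ is the suspension spectrum of the cyclic bar construction of the pointed monoid $\bigvee_m (S^s)^{\wedge m}$, cf.\ \cite[\S 7]{HM}. Decomposing by word length gives
$$\THH(R) \simeq \bS \vee \bigvee_{m \geq 1}\Sigma^\infty Z_m, \qquad Z_m := \bT_+ \wedge_{C_m}(S^s)^{\wedge m}.$$
The trace of $\xi$ has no component in the first summand, because $\xi$ is killed by the augmentation $R \to \bS$. For the others, the tom Dieck splitting gives
$$\pi_{s+1}^C(\Sigma^\infty Z_m) \cong \bigoplus_{H \leq C}\pi_{s+1}^S\big((Z_m^H)_{hC/H}\big).$$
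The space $Z_m^H$ is a point unless $H \subset C_m$, and then it is $\bT_+ \wedge_{C_m} S^{sm/|H|}$. If $m/|H| \geq 2$ this is $(2s-1)$-connected, so only $H = C_m$ contributes. Therefore the trace of $\xi$ is a sum of classes coming from the subspaces
$$\bT_+ \wedge_{C_m} S^s \subset Z_m \quad\text{with}\quad C_m \subset C.$$
The restriction of $\phi$ to such a subspace is adjoint to a $C_m$-map $S^s \subset (S^s)^{\wedge m} \to \bS$, which is $p$-locally null by Lemma \ref{lem:euler}.
\end{proof}

It remains to prove the lemma, for which we use the classical method of Euler classes and Adams operations in equivariant $K$-theory.

\begin{proof}[Proof of Lemma \ref{lem:euler}]
Localise everything at $p$, and write $z \in \pi_s^C(\bS)$ for the restriction of $f$. If $n=1$ then $z \in \pi_s^S = 0$. If $n > 1$, the geometric $C_p$-fixed points of $f$ form a map of the same kind for the group $C/C_p$. By induction, $z$ lies in the kernel of $\pi_s^C(\bS) \to \pi_s^{C/C_p}(\bS)$, so it is the image of a class
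$$y \in \pi_s^C(EC_+) \cong \pi_s^S(BC_+).$$
We will show that the $e$-invariant of $z$ vanishes, and then that this forces $y=0$.

Let $V$ be a complex representation of $C$. The groups of stable $C$-maps from $S^{s+V}$ and from $S^{s+1+V}$ to $\bS$ are torsion, as all fixed spheres have positive dimension. So a map $S^{s+V} \to \bS$ is the Bockstein of a unique map $S^{2i+V} \to \bS \wedge \bQ/\bZ$. Composing with the unit of equivariant complex $K$-theory and using the Thom isomorphism gives an element $e_V \in R(C) \otimes \bQ/\bZ$. Restricting the map to $S^s$ multiplies this element by the Euler class $\prod (1-L)$, where $V = \bigoplus L$ is a decomposition into characters.

Put $r = 1+n$. As $r$ is prime to $p$, the Adams operation $\psi^r$ is a stable operation in $p$-local $C$-equivariant $K$-theory \cite{HK}. It fixes the unit, and it acts trivially on $R(C)$. By the formula for its effect on Thom classes,
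\begin{equation}\label{eq:adams}
(r^i \cdot \sigma - 1) \cdot e_V = 0, \quad\text{where}\quad \sigma = \prod (1 + L + \cdots + L^{r-1}).
\end{equation}

Now write $\rho = 1 \oplus \bar\rho$. As $n$ is odd and $s \geq 4$, we may give $V = s\bar\rho$ a complex structure in which it contains two copies of $\bar\rho \otimes \bC$. Let
$$\theta = \prod_{L \neq 1}(1-L) \in R(C)$$
be the Euler class of $\bar\rho \otimes \bC$. Its character is $n$ on the generators of $C$ and is zero elsewhere, so $\theta^2 = n\theta$. The character of $\sigma$ is $1$ on the generators, because $V$ has no trivial summand and $r \equiv 1 \bmod n$, so $\theta\sigma = \theta$. Multiplying \eqref{eq:adams} by $\theta$ therefore gives $(r^i-1) \cdot\theta \cdot e_V(f) = 0$. As $p$ does not divide $i$, the number $r^i-1$ is a $p$-local unit times $n$. It follows that $\theta^2 \cdot e_V(f) = 0$. The Euler class of $V$ is divisible by $\theta^2$, and hence $e_0(z) = 0$.

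The class $y$ is also the Bockstein of a unique class with $\bQ/\bZ$-coefficients, and $e_0(z)$ is the image of that class under
$$\pi_{2i}^S(BC_+;\bQ/\bZ) \lra KU_{2i}(BC_+;\bQ/\bZ) \cong KU^C_{2i}(EC_+;\bQ/\bZ) \lra KU_{2i}^C(S^0;\bQ/\bZ).$$
The last map is an isomorphism. Indeed, the cofibre of $EC_+ \to S^0$ is $S^{\infty L}$ for a faithful character $L$, so its $K$-homology is obtained by inverting $1-L$. This is rational, because $(1-L)^n$ is divisible by $p$. We conclude that $y$ maps to zero in $KU_s(BC_+)$.

As $\pi_s^S = 0$, it remains to see that the map $\pi_s^S(BC) \to \widetilde{KU}_s(BC)$ of reduced groups is injective. Let $\ell$ be the connective Adams summand and $J \to \ell \to \Sigma^{2p-2}\ell$ be the fibre sequence defining the image-of-$J$ spectrum. The map factors as
$$\pi_s^S(BC) \lra \tilde{J}_s(BC) \lra \tilde\ell_s(BC) \lra \widetilde{KU}_s(BC).$$
The first arrow is an isomorphism because $s+1 < 2p^2-2p-2$. The reduced homology of $BC$ lies in odd degrees, so the Atiyah--Hirzebruch spectral sequences for $\ell$ and $KU$ collapse. Hence $\tilde\ell_*(BC)$ vanishes in even degrees, which makes the second arrow injective. The third is injective on associated graded groups, and so is injective.
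\end{proof}

\section{The circle has a class with non-zero trace}\label{sec:circle}

\begin{proposition}\label{prop:circle}
There is a class $x \in \pi_{s+1}A(S^1)$ such that
$$\lambda(x) = \sum_{a=0}^{b} c_a \cdot [t^{p^a}] \quad\text{with}\quad \sum_{a=0}^b c_a \neq 0 \in \bF_p$$
for some $b \geq 0$.
\end{proposition}

We will find a class for the trivial group, and then lift it to the group $\bZ[1/p]$. Let $Y$ be the $p$-localisation of the fibre of the map of cyclotomic spectra $\THH(\bS) \to \THH(\bZ)$; its homotopy groups are finite. For a group $\Gamma$, let $K^{rel}(\Gamma)$ be the fibre of $A(B\Gamma) \to K(\bZ[\Gamma])$. This spectrum is rationally trivial \cite{Waldhausen}, and by the theorem of Dundas, Goodwillie and McCarthy \cite{DGM} the trace gives an equivalence
\begin{equation}\label{eq:DGM}
K^{rel}(\Gamma)^\wedge_p \simeq \TC(Y \otimes \Sigma^\infty_+LB\Gamma).
\end{equation}

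\begin{lemma}\label{lem:orbits}
For connective $p$-cyclotomic spectra $E$ (with $\bT$-action) there is a natural isomorphism
$$\pi_{s+1}\TC(Y \otimes E) \cong \pi_{s+1}\big(\Sigma (Y \otimes E)_{h\bT}\big)^\wedge_p.$$
\end{lemma}

\begin{proof}
We filter $\bS_{(p)}$ by its connective covers. By \cite[Appendix A]{AMMN}, see also \cite[\S C.5]{HW}, this gives a decreasing $\bT$-equivariant filtration $F^m$ of $\THH(\bS_{(p)})$ whose associated graded is $\THH$ of the associated graded ring, together with compatible Frobenius maps $F^m \to (F^{pm})^{tC_p}$. Each $F^m$ is $m$-connective, being a colimit of $m$-connective spectra. The graded piece in filtration $0$ is $\THH(\bZ_{(p)})$, and those in filtrations $0 < m < 2p-3$ vanish. Thus $Y \simeq F^{2p-3}$.

Put $c = p(2p-3)$ and $\bar{Y} = F^{2p-3}/F^c$. The Frobenius of $\bar{Y}$ factors through the map $(F^c/F^{pc})^{tC_p} \to \bar{Y}^{tC_p}$, so it is equivariantly nullhomotopic. A choice of nullhomotopy gives one for $\bar{Y} \otimes E$, naturally in $E$. The formula of Nikolaus and Scholze \cite{NS} then identifies $\TC(\bar{Y} \otimes E)$ with the $p$-completed fibre of the canonical map $(\bar{Y} \otimes E)^{h\bT} \to (\bar{Y} \otimes E)^{t\bT}$, which is $(\Sigma(\bar{Y} \otimes E)_{h\bT})^\wedge_p$.

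Finally, $F^c \otimes E$ is $c$-connective, so its topological cyclic homology is $(c-1)$-connective. As $s+1 \leq 6p-2 \leq c-2$, replacing $Y$ by $\bar{Y}$ changes neither of the groups in the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
By \cite[\S 5]{BHM}, $\TC(\bS)$ is the homotopy pull-back of the transfer $(\Sigma\Sigma^\infty_+B\bT)^\wedge_p \to \bS^\wedge_p$ along the zero map of $\bS^\wedge_p$, and the second map in \eqref{eq:BHM} is the projection. As $\pi_{s+1}^S$ vanishes at $p$, there is a class in $\pi_{s+1}\TC(\bS)$ on which $\lambda$ is non-zero. B\"okstedt and Madsen \cite{BoM} have shown that $\TC(\bZ)$ agrees in positive degrees with the $p$-completion of $J \vee \Sigma J \vee \Sigma^3 ku$. As $p-1$ does not divide $i$, it follows that $\pi_{2i}\TC(\bZ) = 0$. So our class lifts to some $x_0 \in \pi_{s+1}\TC(Y)$. By Lemma \ref{lem:orbits} this group is finite.

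Now let $\Gamma = \bZ[1/p]$, written additively. The components $L_\gamma$ of $LB\Gamma$ are indexed by $\gamma \in \Gamma$. Each is equivalent to $B\Gamma$, and so has the $\bF_p$-homology of a point. The Frobenius of $\Sigma^\infty_+LB\Gamma$ is induced by the $p$th power map on loops, which sends $L_\gamma$ to $L_{p\gamma}$. Hence
$$E := \bigvee_{a \in \bZ}\Sigma^\infty_+L_{p^a}$$
is a summand of $\Sigma^\infty_+LB\Gamma$ as a $p$-cyclotomic spectrum. The composition $\Sigma^\infty_+L_1 \to E \to \bS$ is $\bT$-equivariant and is a $p$-adic equivalence. By Lemma \ref{lem:orbits} the map
$$\pi_{s+1}\TC(Y \otimes E) \lra \pi_{s+1}\TC(Y)$$
is therefore split surjective, and $x_0$ lifts to an element $x_1$ of finite order.

Using \eqref{eq:DGM}, consider $x_1$ as an element of $\pi_{s+1}(K^{rel}(\Gamma)^\wedge_p)$. As $K^{rel}(\Gamma)$ is rationally trivial, its $p$-localisation is the fibre of the map from its $p$-completion to the rationalisation of that completion. So $x_1$, being torsion, comes from $\pi_{s+1}K^{rel}(\Gamma)_{(p)}$. Let $x_2 \in \pi_{s+1}A(B\Gamma)_{(p)}$ be the resulting class. Its cyclotomic trace lies in the summand $\TC(E)$, so $\lambda(x_2)$ is supported on the elements $p^a$. By naturality for $\Gamma \to 1$, its coefficients add up to $\lambda(x_0) \neq 0$.

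Algebraic $K$-theory commutes with filtered colimits, so a multiple of $x_2$ by an integer prime to $p$ comes from one of the infinite cyclic subgroups $p^{-m}\bZ \subset \Gamma$. With $t$ the generator $p^{-m}$, this is the required class $x$.
\end{proof}

\section{Proof of Theorems \ref{thm:C} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Of the two values of $i$, choose the one for which $\epsilon_d \cdot (-1)^{i+1} = 1$, and put $k = s-1$. Note that $d \geq 18p-8 \geq 3s+1$. Let $x$ be the class of Proposition \ref{prop:circle}, let $y \in \pi_s\cS^{\Diff}(S^1 \times D^{d-1})$ be the class obtained from it by Proposition \ref{prop:realise}, and let $\omega$ be the image of $y$ in $\pi_k\Diff_\partial(S^1 \times D^{d-1})$. By Lemma \ref{lem:duality} we have
\begin{equation}\label{eq:symmetric}
\lambda(x + \epsilon_d \cdot\bar{x}) = \sum_{a=0}^b c_a \cdot \big([t^{p^a}] + [t^{-p^a}]\big).
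\end{equation}

For (i), let $\Gamma = \pi_1(M)$ and use the classifying map $M \to B\Gamma$ and Lemma \ref{lem:descend} to form
$$\Theta : \pi_s\cS^{\Top}(M) \overset{\tau}\lra \pi_{s+1}\Wh^{\Top}(B\Gamma) \lra \bF_p[\pi_0(LB\Gamma)]/\bF_p\cdot[1].$$
By Lemma \ref{lem:haut} and Proposition \ref{prop:vanishing} this vanishes on $\pi_sG_\partial(M)$. By \eqref{eq:les} it therefore descends to the image of $\pi_s\cS^{\Top}(M)$ in $\pi_k\Homeo_\partial(M)$. Proposition \ref{prop:realise} and \eqref{eq:symmetric} show that $\Theta(e_*\omega)$ is represented by
\begin{equation}\label{eq:vg}
v_g := \sum_{a=0}^b c_a \cdot \big([g^{p^a}] + [g^{-p^a}]\big) \in \bF_p[\pi_0(LB\Gamma)].
\end{equation}
Some of these conjugacy classes may coincide, but the sum of the coefficients is $2\sum_a c_a \neq 0$. If no $g^{p^a}$ is trivial then the class $[1]$ does not occur in $v_g$, and so $\Theta(e_*\omega) \neq 0$.

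For (ii) we use instead the map $M \to *$ and the homomorphism
$$\pi_s\cS^{\Diff}(M) \overset{\tau}\lra \pi_{s+1}\Wh^{\Diff}(*) \lra \bF_p.$$
It vanishes on $\pi_sG_\partial(M)$ for the same reasons, applied to the trivial group, and it sends $e_*y$ to $2\sum_a c_a \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We take $p=5$ and keep the notation of the last proof. For each $\gamma \in \Gamma$ the element $g = \gamma^2$ preserves orientation, so it is represented by the core of an embedded solid torus $e_g$, which we take to be smooth if $M$ is. It is enough to show that the classes $(e_g)_*\omega$ do not lie in a finitely generated subgroup of $\pi_k\Homeo_\partial(M)$.

If they did, the vectors \eqref{eq:vg} would all be supported on a single finite set $\Phi$ of conjugacy classes, which we may suppose contains $[1]$ and is closed under inversion. No $v_g$ is zero, as its coefficients have non-zero sum. So for each $\gamma$ there is an $a \leq b$ with $[\gamma^{2 \cdot 5^a}] \in \Phi$. Raising to the power $5^{b-a}$, we find that the $(2 \cdot 5^b)$th powers in $\Gamma$ fall into at most $(b+1) \cdot|\Phi|$ conjugacy classes. This contradicts the hypothesis.
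\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Part (ii) is Theorem \ref{thm:C} (ii) with $p=5$. For part (i), suppose first that $\pi_1(M)$ contains an orientation-preserving element $g \neq 1$, as it does whenever it has more than two elements. The order of $g$ cannot be both a power of $5$ and a power of $7$. So Theorem \ref{thm:C} (i) applies, with $p=5$ or $p=7$, to a solid torus with core $g$. This gives a non-zero class in degree $16$, $24$, $26$ or $38$, and does not require $M$ to be smooth or closed.

We are left with closed smooth manifolds which are either simply-connected, or non-orientable with fundamental group of order two. For these we show that $\pi_3\Homeo(M) \otimes \bQ \neq 0$. We use surgery to make a block bundle over a sphere with a prescribed Pontrjagin class, a technique which may be found in \cite[\S 5]{HSS} and \cite[\S 5]{ERW}.

Let $\widetilde{\cS}(M)$ be the topological block structure space, and consider the surgery exact sequence of groups
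$$\pi_4\widetilde{\cS}(M) \lra [S^4 \wedge M_+, G/\Top] \lra L_{d+4}(\bZ[\pi_1(M)], w_1).$$
Let $\nu$ be the normal invariant pulled back from a generator of $\pi_4(G/\Top)$. Its first rational Pontrjagin class is a non-zero multiple of the generator $u \in H^4(S^4;\bQ)$. If $M$ is simply-connected, we can cancel the surgery obstruction of $\nu$ by adding a normal invariant supported on the top cell, and this does not change $p_1$. In the other case the $L$-group is finite \cite[Theorem 13A.1]{Wall}, and we replace $\nu$ by a multiple. Either way we obtain an element of $\pi_4\widetilde{\cS}(M)$.

As we are in the stable range of \cite{Igusa}, a theorem of Burghelea and Lashof \cite{BL} shows that $\pi_4\cS^{\Top}(M) \to \pi_4\widetilde{\cS}(M)$ is surjective after inverting $2$. So there is a class $y \in \pi_4\cS^{\Top}(M)$, represented by a topological bundle $E \to S^4$ and a fibre homotopy equivalence $\varphi : E \to S^4 \times M$, for which
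$$p_1(E) = \varphi^*(p_1(M) + c \cdot u) \quad\text{with}\quad c \neq 0.$$
The same holds for every non-zero multiple of $y$.

Suppose that such a multiple came from $\pi_4G(M)$. Then we could take $E = S^4 \times M$, and since $\varphi^*u = u$ we would have $\varphi^*p_1(M) = p_1(M) - c \cdot u$ for some $c \neq 0$. Let $n \geq 1$ be least such that $p_1(M)^n = 0 \in H^*(M;\bQ)$. Then
$$0 = \varphi^*\big(p_1(M)^n\big) = -n \cdot c \cdot u \cdot p_1(M)^{n-1} \neq 0,$$
which is absurd. By \eqref{eq:les} the image of $y$ in $\pi_3\Homeo(M)$ has infinite order. \qed

\end{document}
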